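# Optimal Multi-Item Auctions with I.I.D. Values Are EXP-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu, Liu and Wang proved that optimal dominant-strategy auction design with i.i.d. values is #P-hard, both for one buyer and for two items. We determine its exact complexity. Comparing the optimal revenue with a threshold is EXP-complete for every fixed number of buyers, and for every fixed number $m\ge2$ of items. For one buyer, and for every fixed $m\ge2$, constructing an optimal mechanism is also EXP-hard. These problems therefore have no polynomial-time algorithm, unconditionally.

## 1. Introduction

A seller has $m$ items and faces $n$ additive buyers. All $nm$ values are drawn independently from a distribution $F$ with $K$ support points. The input lists the rational support points and probabilities in binary, and $n,m$ in unary. A *mechanism* may be randomized, and must be dominant-strategy incentive compatible (DSIC) and ex-post individually rational (IR). Let $\mathrm{OPT}$ be the largest expected revenue of a mechanism.

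**Previous results.** Daskalakis, Deckelbaum and Tzamos [5] proved #P-hardness for one buyer with independent, non-identical items. For i.i.d. values, the best lower bounds are due to Liu, Liu and Wang [9, Theorems B and C]: computing $\mathrm{OPT}$ and constructing an optimal mechanism are #P-hard for $n=1$, and also for $m=2$.

Polynomial time suffices for $m=1$ [11], for $K=2$ [9], and when two of $n,m,K$ are fixed [4, 6]. In general the problem is a linear program with $K^{nm}$ report profiles [4], so it lies in EXP. We close the gap between #P and EXP.

**Theorem.** *Fix a language $\mathcal L\in\mathrm{EXP}$, and fix either $n=1$ or any $m\ge2$. A polynomial-time algorithm maps each word to an instance with that $n$ or $m$, rationals $\vartheta$ and $\varepsilon>0$, and $m$ report profiles, such that:*

1. *$\mathrm{OPT}\ge\vartheta+\varepsilon$ if the word is in $\mathcal L$, and $\mathrm{OPT}\le\vartheta-\varepsilon$ otherwise.*
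2. *For any mechanism with revenue at least $\mathrm{OPT}-\varepsilon$, membership in $\mathcal L$ can be decided in polynomial time from its outcomes at these profiles, given to within $\varepsilon$.*

*Part 1 also holds for every fixed $n\ge2$. For $n=1$, it is EXP-complete to decide whether posting the grand bundle at a given price is optimal.*

This has three consequences.

- **Classification.** Let $K$ be part of the input, and let each of $n,m$ be either fixed or part of the input. Deciding $\mathrm{OPT}\ge\vartheta$ is in P if $m=1$ or if both are fixed. In every other case it is EXP-complete under many-one reductions.
- **Unconditional lower bounds.** For $n=1$ or fixed $m\ge2$, the time hierarchy theorem gives a worst-case lower bound of $2^{s^{\Omega(1)}}$ on inputs of length $s$. It applies both to computing $\mathrm{OPT}$ and to evaluating an optimal mechanism, whichever one is chosen.
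- **Dominant strategies versus Bayesian incentives.** For fixed $m$, the optimal Bayesian incentive compatible revenue is computable in polynomial time [2]. The complexity separation between the two notions, which is conditional in [9], therefore holds unconditionally.

**Method.** We perturb a two-point prior so that the relevant types lie in a very thin slab just below a grand-bundle price. Inside the slab, a product prior can place prescribed weights on a prescribed planar point set. The main new tool, Lemma 2, chooses weights that force the buyer's convex utility function to be a combination of prescribed functions with prescribed rewards.

With one buyer, we put such a gadget on each edge of a hypercube. With a fixed number of items, the buyers act as tape cells and interact through the supply constraint. The perturbed two-point prior, the digit encoding and the very high value of Section 4 adapt devices from [9]; for the last, see also [8].

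**Conventions.** The *yes-case* and *no-case* refer to whether the word is in $\mathcal L$. For a vector $x$, $|x|$ is its coordinate sum. We write $\mathbf 1_j$ for the $j$th unit vector, and $\bar x=|x|/m$ for an allocation $x$.

Each reduction has a small rational parameter $\delta$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on data chosen before $\delta$, but not on $\delta$. They all lie between $2^{-\mathrm{poly}}$ and $2^{\mathrm{poly}}$ in the length of the word. Thus "sufficiently small" and "sufficiently large" cost polynomially many bits.

## 2. A game for EXP

A *game* has $k\ge2$ cells, each holding a bit, and states $G=G_1\sqcup\dots\sqcup G_k$, with indices modulo $k$. It has a start state $g_0\in G_1$, some accepting states, and a list of moves
$$(g,b)\to(g',b'),(g'',b''),\qquad g\in G_i,\quad g',g''\in G_{i+1}.$$
Such a move is available at position $(g,\xi)$, where $\xi\in\{0,1\}^k$, if $\xi_i=b$. A fair coin selects one of the two outcomes, which gives the new state and the new bit $\xi_i$.

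One player chooses the moves. She may stop at any time, and she wins if she stops in an accepting state. Let $V(g,\xi)$ be the supremum of her winning probability. It satisfies the *Bellman inequalities*: it is at least the payoff from stopping, and at least the average of $V$ over the outcomes of each available move.

**Lemma 1.** *From a word one can compute in polynomial time a game with the following properties, for every $\xi$. Each play from $(g_0,\xi)$ has at most $T=|G|2^k$ moves, and needs at least $k$ moves to reach an accepting state. Moreover, $V(g_0,\xi)=1$ in the yes-case and $V(g_0,\xi)\le\frac12$ in the no-case.*

This is a scaled-up form of the small-space public-coin proofs of Goldwasser, Kalai and Rothblum [7]. We include a proof based on sum-check [10].

*Proof.* View a machine for $\mathcal L$ as a cellular automaton on $\mathbb Z/2^s\cong\{0,1\}^s$, with $s$ polynomial, whose answer appears in cell $0$ at time $2^s$. Embed its alphabet in a field of size $2^{2s+O(1)}$. Its configurations satisfy
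$$C_{t+1}(x)=\phi\bigl(C_t(x-1),C_t(x),C_t(x+1)\bigr)$$
for a polynomial $\phi$ of constant degree. Their multilinear extensions therefore satisfy
$$\tilde C_{t+1}(z)=\sum_{x^1,x^2,x^3\in\{0,1\}^s}A(z,x^1,x^2,x^3)\,\phi\bigl(\tilde C_t(x^1),\tilde C_t(x^2),\tilde C_t(x^3)\bigr),$$
where $A$ is the multilinear extension of the indicator of $(x^1,x^2,x^3)=(z-1,z,z+1)$.

Sum-check reduces a claimed value of $\tilde C_{t+1}$ to a claim about $\tilde C_t$ at three points. The prover then sends the restriction of $\tilde C_t$ to a quadratic curve through those points. The verifier checks the claim against it and continues at a random point of the curve. A false claim becomes true in one such stage with probability $O(s)/2^{2s+O(1)}$. For a suitable field size, the total error over $2^s$ stages is at most $\frac12$. The verifier evaluates $A$ and $\tilde C_0$ by brute force. It uses polynomial space and public coins, and it always halts.

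Give the verifier a binary work tape with $k$ cells, and store its control state and head positions in the game state. Sweep the cells cyclically. The first sweep erases the tape, and later sweeps act only at the head. The prover's bits are the player's choices. No play from a start position repeats a position, which gives the bound $T$. ∎

## 3. Programming convex functions in the plane

Let $N\le L$ be positive integers, with $N$ in unary. Use coordinates $(\sigma,\lambda)$ on the rectangle $\mathcal D=[0,L]\times[0,1]$.

A *grid* is a finite set $X\subset\mathcal D$, divided into *columns* according to $\lambda$, in which every column contains its points with $\sigma=0$ and $\sigma=L$. Let $X^-$ be the set of grid points with $\sigma<L$. For $z\in X^-$, let $z^+$ be the next point of its column, at distance $d_z$, and put
$$DU(z)=\bigl(U(z^+)-U(z)\bigr)/d_z .$$
Let $\mathcal K$ be the cone of triples $P=(U,q,h)\in\mathbb R^X\times\mathbb R^{X^-}\times\mathbb R$ such that $U$ is the restriction of a convex function on $\mathcal D$ and
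$$0\le U\le h,\qquad 0\le q\le DU.$$
Later, $U$ will be a utility, $q$ an allocation, and $h$ the utility of a type at the bundle price.

**Lemma 2.** *Suppose we are given a rational $C_0\ge1$ and, for each index $e$ in a finite list, a rational $R_e$ and finitely supported rational distributions $\mu_e^0,\mu_e^1$ on $[0,N]$ with a common mean $\pi_e\in(0,N)$. Suppose the $\pi_e$ are distinct. In polynomial time one can compute functions $U_e$ on $\mathbb R\times[0,1]$, a grid $X$, and a form*
$$\Phi(U,q,h)=\sum_{z\in X^-}w_zq(z)-w_*h,\qquad w_z,w_*>0,$$
*with the following properties.*

**(a)** *$U_e$ is a maximum of affine pieces: $0$, $\sigma-\pi_e$, and others with $\sigma$-slope in $(0,1)$. For $b=0,1$, we have $U_e(\sigma,b)=\mathbb E_{s\sim\mu_e^b}(\sigma-s)_+$. If $\mu^1_e$ is a point mass, all pieces are nonincreasing in $\lambda$.*

**(b)** *Each $U_e$ is affine on each segment $[z,z^+]$. The column $\lambda=b\in\{0,1\}$ consists of $\sigma=0,1,\dots,N,L$ and the atoms of the $\mu_e^b$. The $U_e$ and the column positions are the same for all $L>N$.*

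**(c)** *$P_e=(U_e,DU_e,L-\pi_e)$ lies in $\mathcal K$, and $\Phi(P_e)=R_e$.*

**(d)** *Every $P=(U,q,h)\in\mathcal K$ can be written as*
$$P=\sum_e\omega_eP_e+P',\qquad \omega\ge0,\quad P'=(U',q',\rho)\in\mathcal K,\quad \Phi(P')\le-C_0\rho .$$
*If $DU\le1$, then $\sum_e\omega_e\le1$.*

By (a) and convexity, $U_e=(\sigma-\pi_e)_+$ whenever $\sigma\notin(0,N)$.

*Proof.* **Step 1: one function.** Let $s_1<\dots<s_r$ be the atoms of $\mu^0_e$. On the side $\lambda=0$, put $\ell_j=\sum_{l\le j}\mu_e^0(s_l)(\sigma-s_l)$, and let $o_j$ be its zero. Then $s_1=o_1<\dots<o_r=\pi_e$ and $o_j\le s_j$.

Extend $\ell_r$ to the plane as $\sigma-\pi_e$, and start from $\max(0,\ell_r)$. For $j=r-1,\dots,1$, choose a point $z_j$ on the line $\ell_{j+1}=0$ with $\lambda$-coordinate $\lambda_j\in(\frac j{2r},\frac{j+1}{2r})$. Extend $\ell_j$ affinely by $\ell_j(z_j)=0$, and add it to the maximum. The line $\ell_j=0$ is
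$$\sigma=o_j+\lambda\sum_{l=j}^{r-1}\frac{o_{l+1}-o_l}{\lambda_l},\tag{1}$$
so $\ell_j$ is nonincreasing in $\lambda$.

Within $\lambda\ge0$, the set where $\ell_j\ge\max(0,\ell_{j+1})$ is the triangle $T_j$ with vertices $(o_j,0)$, $(s_{j+1},0)$ and $z_j$. On $T_j$, the previous maximum equals $\max(0,\ell_{j+1})$. This is clear for $j=r-1$. For smaller $j$, the line $\ell_{j+1}=0$ cuts $T_j$ into two triangles. One lies in $T_{j+1}$, and the other has its vertices in the convex zero set of the previous maximum.

So adding $\ell_j$ changes the function only on $T_j$. It replaces the crease from $z_j$ to $(o_{j+1},0)$ by two sides of $T_j$.

Perform the mirror construction for $\mu_e^1$ at the side $\lambda=1$. The two constructions change disjoint halves of the strip, and the result $U_e$ satisfies (a). Its creases form a tree with leaves on the two sides, which otherwise lies in the interior of $\mathcal D$. Three pairwise nonparallel edges meet at each branch point.

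**Step 2: general position.** First draw all the distinct lines $\sigma=\pi_e$. Then choose the branch points of all the trees one at a time. Each choice adds two lines, which join $z_j$ to two fixed boundary points that are not on the line along which $z_j$ moves.

Require that $z_j$ lie on no other earlier line, and that the new lines avoid all earlier intersection points in the open strip. This excludes polynomially many positions. So one of polynomially many equally spaced candidates for $\lambda_j$ works, and bit lengths stay polynomial by (1). In the open strip, different trees now meet only in transversal crossings of exactly two edges.

Call the maximal regions of $\mathcal D$ on which $\sum_eU_e$ is affine *faces*. They are convex polygons. The *center* of a face is the average of its vertices. Draw a column through every vertex and every center. On each column, take the vertices, the centers, the points of the trees, and the points with $\sigma\in\{0,\dots,N,L\}$. This grid satisfies (b), and $P_e\in\mathcal K$.

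**Step 3: rigidity.** Let $z_0$ be the center of the face on which all $U_e$ vanish. Put
$$\mathcal J(U)=U(z_0)+\sum_{\text{faces}}\bigl(\text{average of $U$ over the vertices}-U(\text{center})\bigr).$$
For nonnegative convex $U$ we have $\mathcal J(U)\ge0$. We claim that equality implies $U=\sum_e\omega_eU_e$ with $\omega\ge0$.

Equality makes $U$ affine on every face and zero on the face of $z_0$. Subdivide the trees at their crossings. Across each resulting segment of tree $e$, the jump of $\nabla U$ is normal to the segment. By convexity, it is a nonnegative multiple of the jump of $\nabla U_e$.

The jumps around an interior node sum to zero, as in Maxwell's equilibrium condition for polyhedral surfaces. At a crossing, this forces equal multipliers on opposite segments. At a branch point, it forces all three multipliers to agree. Each tree is connected, so it has a single multiplier $\omega_e$. Then $U-\sum_e\omega_eU_e$ is affine and vanishes on a face, which proves the claim.

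**Step 4: the form.** For $P\in\mathcal K$, let $\tilde U(z)$ be the sum of $d_{z'}q(z')$ over the points $z'$ preceding $z$ in its column. Put $S_\lambda=h-\tilde U(L,\lambda)$. Along column $\lambda$, the function $U-\tilde U$ is nondecreasing and lies in $[0,S_\lambda]$. If there are $M$ faces, then
$$\Lambda(P):=(M+2)\sum_\lambda S_\lambda+\mathcal J(\tilde U)\ \ge\ \sum_\lambda S_\lambda+\mathcal J(U)\ \ge\ 0 .$$
The form $\Lambda$ is linear in $(q,h)$. Its coefficient on $h$ is positive, and its coefficient on $q(z)$ is at most $-d_z$. By Step 3, its zeros in $\mathcal K$ are exactly the nonnegative combinations of the $P_e$.

The vectors $DU_e$ are linearly independent. Indeed, a relation among them gives a relation among the $U_e$ at all vertices, hence on all of $\mathcal D$, whereas each $U_e$ has a crease of its own. So we can compute a vector $v$ with $v\cdot DU_e=R_e$ for all $e$. Put $\Phi=v\cdot q-C\Lambda$, which satisfies (c) for any $C$.

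Convexity on $X$ is expressed by inequalities that each involve at most four points. Hence the section $h=1$ of $\mathcal K$ is a polytope whose vertices have polynomial bit length. At each vertex, either $\Lambda=0$ or $\Lambda\ge2^{-\mathrm{poly}}$. Choose $C=2^{\mathrm{poly}}$ so that all $w_z>0$, and so that $\Phi\le-C_0$ at the vertices of the second kind. Decomposing $P$ into extreme rays gives the decomposition in (d).

Finally, at the last point of $X^-$ in an interior column, $DU_e=1$ for every $e$ and $DU'\ge0$. Hence $\sum_e\omega_e\le DU$ there. ∎

## 4. Menus near a two-point prior

An *option* is a pair $(x,s)$ of an allocation and a price. A *menu* is an incentive compatible, IR mechanism for one buyer. Any finite list of options that contains $(0,0)$ defines a menu, and mixtures of menus are menus. A mechanism gives each buyer a menu for each *context*, that is, each profile of the other reports.

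Let $m\ge2$, and write $f$ for probabilities under $F$ and its products. Call $F$ *admissible* if it is supported in $[a,a+1]$ and
$$f(a)=p,\qquad f(a+1)\ge\tfrac12,\qquad a=2p^{1-m}.$$
Put $c=ma+1$ and $\psi=ma/2$, and let $B$ be the set of types $t$ with $|t|\ge c$. The *weight* of a set of types is $ma$ times its probability. Let $Q_0$ be the menu that posts the grand bundle at price $c$.

For a menu $Q$, put $y=\frac1m\sum_j\max_tx_j(t)$, and define its *excess* by
$$\mathrm{Ex}(Q)=\mathrm{Rev}(Q)-f(B)(c-\psi)y-\psi\sum_{t\in B}f(t)\bar x(t).$$
Then $\mathrm{Ex}(Q)\ge\mathrm{Rev}(Q)-f(B)c$, with equality if all types in $B$ receive the grand bundle.

*Symmetrizing* a menu means averaging it over all permutations of the items. This preserves the revenue and the average of $\bar x$ over each orbit of types, and it does not decrease the excess. For a symmetric menu and any $t\in\mathbb R^m$, let $u(t)$ be the maximum of $t\cdot x-s$ over its options and $(0,0)$. Put $t^*=a\mathbf 1+\mathbf 1_1$ and $u^*=u(t^*)$.

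**Lemma 3.** *Let $F$ be admissible and $Q$ symmetric.*

**(a)** *Let $t\ge a\mathbf 1$ be a real vector with $|t|\le c$, and let $x$ be the allocation of a best option at $t$. With $x_{\max}=\max_jx_j$,*
$$u^*\ge u(t)+(c-|t|)\,x_{\max}+\sum_j(t_j-a)(x_{\max}-x_j).$$

**(b)** $\ \mathrm{Ex}(Q)\le m(a+1)\sum_{t\notin B}f(t)\bar x(t)-f(B)u^*$.

*Proof.* For (a), choose $j$ with $x_j=x_{\max}$, and expand $u^*\ge u(t)+(a\mathbf 1+\mathbf 1_j-t)\cdot x$.

For (b), let $(x^*,s^*)$ be the option of $t^*$, so that $s^*\le ma\bar x^*+y-u^*$. Any type can take a random permutation of this option, so $u(t)\ge|t|\bar x^*-s^*$. Also $t\cdot x(t)\le ma\bar x(t)+(|t|-ma)y$. Together these give
$$s(t)-(c-\psi)y-\psi\bar x(t)\le-u^*-\psi\bigl(y-\bar x(t)\bigr)+m(y-\bar x^*).$$
Multiply by $f(t)$ and sum over $B$. The orbit of $t^*$ has probability at least $m/a$, and $\psi m/a\ge m$. So the last two terms have a nonpositive sum. For $t\notin B$, IR gives $s(t)\le m(a+1)\bar x(t)$. ∎

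For several buyers, call a context *quiet* if all its types lie in $\operatorname{supp}(F)^m\setminus B$. Given menus $Q_i(v_{-i})$ on the quiet contexts, put
$$\mathcal E=\sum_i\ \sum_{v_{-i}\text{ quiet}}f(v_{-i})\,\mathrm{Ex}\bigl(Q_i(v_{-i})\bigr).$$
Adding one very high value to the prior reduces the auction to maximizing $\mathcal E$.

**Lemma 4.** *Given an admissible $F$, $n$ and a rational $\epsilon>0$, one can compute in polynomial time a prior $F'$ with one more support point, and rationals $\kappa>0$ and $\Pi_0$, with the following properties.*

**(a)** *Suppose every menu for $F$ satisfies*
$$\mathrm{Ex}(Q)\le\psi\sum_{t\notin B}f(t)\bar x(t).\tag{2}$$
*Then every mechanism for $F'$ earns at most $\kappa(\Pi_0+\mathcal E+\epsilon)$, where $\mathcal E$ is computed from its menus restricted to $\operatorname{supp}(F)^m$.*

**(b)** *Suppose given menus on the quiet contexts have nonnegative prices, give the grand bundle to all types in $B$, and respect supply at all profiles without a type in $B$. Then some mechanism for $F'$ earns at least $\kappa(\Pi_0+\mathcal E-\epsilon)$.*

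*Proof.* Put $\gamma=f(B)(c-\psi)/m$. For large $H$, let $F'$ take the value $H$ with probability $\varpi=\gamma/(H+\gamma)$, and follow $F$ otherwise. Put
$$\kappa=(1-\varpi)^{mn},\qquad \Pi_0=nm\gamma+\psi\bigl(1-(1-f(B))^n\bigr).$$
In this proof, $O(1/H)$ hides a constant that depends on $F,n,m$ and has polynomial bit length. Types and contexts without the value $H$ are called *ordinary*.

(a) By IR, contexts containing $H$ and types containing $H$ at least twice contribute $O(1/H)$. Fix an ordinary context, and let $y_j$ be the largest allocation of item $j$ to an ordinary type. A type whose only $H$ is at item $j$ can obtain utility $Hy_j-m(a+1)$. So she pays at most $H(1-y_j)+2m(a+1)$. Since $\varpi H=(1-\varpi)\gamma$, the revenue is at most $O(1/H)$ plus
$$\kappa\sum_i\mathbb E\bigl[\mathrm{Rev}(Q_i)+m\gamma(1-y)\bigr]=\kappa\sum_i\mathbb E\Bigl[m\gamma+\mathrm{Ex}(Q_i)+\psi\sum_{t\in B}f(t)\bar x_i(t)\Bigr],\tag{3}$$
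where contexts are drawn from $F$.

Apply (2) at the contexts that are not quiet. The terms with $\psi$ then sum to $\psi$ times the expectation of $\sum_i\bar x_i$ on the event that some type is in $B$. By supply, this is at most $\psi(1-(1-f(B))^n)$.

(b) In an ordinary context with $r\ge1$ types in $B$, offer the allocation $\mathbf 1/(r+1)$ at price $c/(r+1)$. Together with the given menus, this respects supply and makes (3) equal to $\kappa(\Pi_0+\mathcal E)$.

In each ordinary context with $H(1-y)\ge m(a+1)$, also offer the grand bundle at price $H(1-y)$. No ordinary type gains from this option. A type containing $H$ gets utility at least $y|t|$ from it, so it is a best option for her. In the remaining ordinary contexts she takes a best existing option. In either case she pays at least $\max(0,H(1-y)-m(a+1))$.

Offer nothing in contexts containing $H$. Supply still holds, and the revenue is at least (3) minus $O(1/H)$. ∎

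## 5. One buyer

### 5.1 Gadgets on the edges of a cube

Take the game of Lemma 1 and number its states $1,\dots,N-1$. Write $[g,b]$ for the unit vectors of $\mathbb R^{G\times\{0,1\}}$. For each cell $i$, define the following *tiles*.

| Tile | Vector $\alpha$ | Reward $r$ |
|---|---|---|
| each move from a state $g\in G_i$ | $[g,b]+\frac12[g',b']+\frac12[g'',b'']$ | $0$ |
| stop, for $g\in G_i$ | $[g,b]$ | $1$ if $g$ accepts, otherwise $0$ |
| start, only for $i=k$ | $[g_0,b]$ | $-\frac12$ |
| padding, for $g\notin G_i\cup G_{i+1}$ | $[g,b]$ | $0$ |
| empty | $0$ | $0$ |

Let $\alpha'\in\mathbb R^G_{\ge0}$ with $|\alpha'|\le2$, and let $\pi\in[N/3,2N/3]$. There is a unique distribution $\mu(\alpha',\pi)$ on $\{0,\dots,N\}$ with mean $\pi$ and mass $\alpha'(g)/10$ at each $g\in G$. It is affine in $(\alpha',\pi)$.

Give each tile two indices $e$, whose means $\pi_e$ lie in this interval and are symmetric about $N/2$. Choose all means distinct. Put
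$$\mu_e^b=\mu\bigl(\alpha(\cdot,b),\pi_e\bigr),\qquad R_e=r-\eta,\qquad \eta=\frac1{k2^{k+1}(T+2)} .$$
For each $i$, apply Lemma 2 with $C_0=40N+1$, and call the grid $X_i$. The integer $L>N$ is fixed in Section 5.4, using only the $U_e$ and the column positions.

An edge $I$ of the cube $[0,1]^k$ in direction $i$ uses the $i$th gadget. Write $\xi^\lambda$ for the point of $I$ whose $i$th coordinate is $\lambda$. Let $W$ be the sum of $w_*$ over all $k2^{k-1}$ edges.

### 5.2 The prior

Let $m=3k$, and let $J$ be a common denominator of all column positions. Put
$$Z=\sum_{j=1}^m(m+1)^j,\qquad \zeta_j=\frac{(m+1)^j}Z,\qquad \tau=\frac1{100mJ^2Z},$$
$$\mathbf d^i=\tau^i\bigl(\mathbf 1_{3i-2}-(2J+1)\mathbf 1_{3i-1}+2J\,\mathbf 1_{3i}\bigr),\qquad \Delta=2m\,m!\,W\delta^2 .$$
Let $p=\delta$ and $a=2\delta^{1-m}$. The values strictly between $a$ and $a+1$ belong to *slots* $1,\dots,m$. Slots $3i-2,3i-1,3i$ form *block* $i$.

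- Slots $j=3i-1$ and $j=3i$ contain $a+\zeta_j+\lambda\mathbf d^i_j$ for every column $\lambda$ of $X_i$. Each such value has probability $\delta$.
- Slot $j=3i-2$ contains $a+\zeta_j+\lambda\tau^i$ for $\lambda\in\{0,1\}$, each with probability $\delta$.
- For each $z=(\sigma,\lambda)\in X_i^-$, slot $j=3i-2$ also contains the *rare* value $a+\zeta_j+\lambda\tau^i-\Delta(L-\sigma)$, with probability $\delta^2w_z$.

The value $a$ has probability $\delta$, and $a+1$ has the remaining probability. For small $\delta$, these values are distinct and the prior is admissible.

For an edge $I$ in direction $i$, define the affine map
$$t_I(\sigma,\lambda)=a\mathbf 1+\zeta+\sum_l\xi^\lambda_l\mathbf d^l-\Delta(L-\sigma)\mathbf 1_{3i-2}.$$
The *main types* are the permutations of $t_I(z)$ for $z\in X_i^-$. The coordinates of $t_I(z)$ are increasing, and its orbit has weight exactly $\Delta w_z/W$.

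A type containing $a+1$ lies in $B$. For any other type, the sign of $|t|-c$ is decided in three stages.

1. Suppose the slots do not all occur exactly once. By uniqueness of base-$(m+1)$ expansions, $|t|$ differs from $c$ by $\Omega(1)$. The highest slot whose count is not $1$ decides the sign.
2. Otherwise block $i$ contributes $\tau^i(\lambda-(2J+1)\lambda'+2J\lambda'')$. The three parameters are multiples of $1/J$ in $[0,1]$, so this vanishes exactly when they are equal. The first nonzero block decides the sign, again with margin $\Omega(1)$.
3. If all blocks vanish, then $|t|=c$ when there is no rare value, and $c-|t|=\Omega(\Delta)$ otherwise. The types with exactly one rare value are the main types.

Summing over the first place at which the sign is decided expresses $f(B)$ through polynomially many multinomial probabilities and products over blocks. So $f(B)$ is computable in polynomial time.

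The types outside $B$ have total weight $O(\delta)$. Those with at least two rare values have weight $O(\delta^3)$.

### 5.3 The no-case

Take any menu and symmetrize it. For an edge $I$ in direction $i$, put
$$U_I=\frac{u\circ t_I}\Delta,\qquad q_I(z)=x_{3i-2}\bigl(t_I(z)\bigr),\qquad h=\frac{u^*}\Delta .$$
Lemma 3(a) and the subgradient inequality show that $P_I=(U_I,q_I,h)\in\mathcal K$.

Lemma 3(a) also gives $\bar x(t)\le u^*/(c-|t|)$ outside $B$. So the types that are not main contribute $O(\delta)u^*$ to the sum in Lemma 3(b). Moreover, at every point $t_I(\sigma,\lambda)$, the coordinates of a best allocation differ by $O(u^*)$. Since $q_I=O(h)$, $1/a=O(\delta)$ and $1-f(B)=O(\delta)$, we obtain
$$\mathrm{Ex}(Q)\le\frac\Delta W\sum_I\Phi(P_I)+O(\delta)u^*.\tag{4}$$
In particular, $\mathrm{Ex}(Q)\le O(u^*)$ in both cases.

Now assume the no-case. Let $\chi_i$ equal $1$ on $G_i$, $-1$ on $G_{i+1}$, and $0$ elsewhere. By the Bellman inequalities and $V(g_0,\cdot)\le\frac12$, every tile on $I$ satisfies
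$$r\le\sum_{g,b}\alpha(g,b)\,\chi_i(g)\,V(g,\xi^b).$$
Put $A_I(g,b)=10\bigl(U_I(g+1,b)-2U_I(g,b)+U_I(g-1,b)\bigr)$, and decompose $P_I$ by Lemma 2(d). Then $A_I(g,b)$ is within $20\rho$ of $\sum_e\omega_e\alpha_e(g,b)$, where $\alpha_e$ is the tile vector of $e$. Also $h\le L\sum_e\omega_e+\rho$. By the choice of $C_0$,
$$\Phi(P_I)\le\sum_{g,b}A_I(g,b)\,\chi_i(g)\,V(g,\xi^b)-\frac\eta Lh.\tag{5}$$

If two edges share a vertex, their points $t_I$ at that vertex with the same $\sigma$ differ by a zero-sum vector of size $O(\Delta)$. Best allocations there are constant across items up to $O(u^*)$. So the corresponding values of $U_I$, and hence of $A_I$, differ by $O(u^*)=O(\Delta h)$.

Sum (5) over the edges. A position $(g,\xi)$ with $g\in G_i$ occurs with a plus sign in direction $i$ and with a minus sign in direction $i-1$. These terms cancel up to $O(\Delta h)$. So (4) gives, for small $\delta$,
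$$\mathrm{Rev}(Q)-f(B)c\le\mathrm{Ex}(Q)\le-\Omega(u^*).\tag{6}$$
Thus $Q_0$ is optimal in the no-case.

### 5.4 The yes-case

Follow a strategy that surely wins from $(g_0,\mathbf 0)$. Place tiles on each edge as follows.

- Each move tile and stop tile gets its expected number of uses on that edge.
- Each padding tile $[g,b]$ gets the expected number of visits to $(g,\xi^b)$.
- The edge at $\mathbf 0$ in direction $k$ gets one start tile $[g_0,0]$.

On every edge, the $(g,b)$ coordinate of the weighted sum of the tiles is then the expected number of visits to $(g,\xi^b)$. The total amount on an edge is at most $T+2$. Divide by $T+2$, fill up to $1$ with the empty tile, and split each tile equally between its two indices.

This gives probability vectors $\omega_I$ with $\sum_e\omega_{I,e}\pi_e=N/2$. The functions $U_I=\sum_e\omega_{I,e}U_e$ agree at shared vertices and satisfy $U_I\ge(\sigma-N/2)_+$. Furthermore,
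$$\sum_{I,e}\omega_{I,e}R_e=\frac1{2(T+2)}-k2^{k-1}\eta=\frac1{4(T+2)}.\tag{7}$$
It remains to realize these functions by a single menu.

Fix $I$ in direction $i$ and $z\in X_i^-$. For each $e$, take the piece that equals $U_e$ on $[z,z^+]$. Let $\ell$ be the $\omega_I$-average of these pieces. Let $q=DU_I(z)$ be its $\sigma$-slope, and put $\theta=\min(q,1-q)$.

Pieces with $\sigma$-slope $0$ or $1$ are constant in $\lambda$. By concavity of $\min(q,1-q)$, the $\lambda$-slope of $\ell$ is therefore bounded by $\theta$ times a constant that depends only on the $U_e$. From $\ell(0,\lambda)\le0$ and $\ell(N,\lambda)\le N/2$ we also get
$$\ell(\sigma,\lambda)\le(\sigma-N/2)_++N\theta\qquad(0\le\lambda\le1).\tag{8}$$

Define the affine coordinates
$$\sigma(t)=L+\frac{|t|-c}\Delta,\qquad \xi_l(t)=\frac{t_{3l}-a-\zeta_{3l}}{2J\tau^l}.$$
Let $\operatorname{dist}_I$ be the affine function that equals the $\ell_1$-distance from $I$ on the cube. Choose a strictly increasing integer vector $\nu$ whose two gaps within each block are $2J$ and $1$, so that $\nu\cdot\mathbf d^l=0$ for all $l$. The *option of $(I,z)$* is the one whose utility at $t$ is
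$$\Delta\Bigl[\ell\bigl(\sigma(t),\xi_i(t)\bigr)-NJ\theta\operatorname{dist}_I\bigl(\xi(t)\bigr)+C\theta\,\nu\cdot(t-a\mathbf 1-\zeta)\Bigr].\tag{9}$$

Write (9) as $\Delta[\ell(\sigma(t),0)+\theta\varphi(t)]$ with $\varphi$ affine. Choose $C$ so that the coordinates of $\nabla\varphi$ are always increasing. Both $C$ and a bound on $|\varphi|$ over $[a,a+1]^m$ depend only on the game, the $U_e$ and the column positions. Fix $L$ so that $L-N$ exceeds this bound.

For small $\delta$, the allocation $q\mathbf 1+\Delta\theta\nabla\varphi$ lies in $[0,1]^m$ and has nondecreasing coordinates. Evaluating (9) at $t_I(z)$, where $\ell\le Lq$, shows that the price is at least $ma\,q(1-O(\Delta))\ge0$.

Offer all permutations of these options, the null option, and the grand bundle at price $c-\Delta(L-N/2)$. The bundle gives utility $\Delta(\sigma(t)-N/2)$.

- *Types in $B$.* Here $\sigma=\sigma(t)\ge L$, and $\ell(\sigma,0)\le\sigma-N/2-\theta(L-N)$. So the bundle is a best option.
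- *A main type $t_{I'}(z')$.* By the rearrangement inequality, permuting an option does not help her. The last term in the bracket of (9) is $O(\Delta)$. If her cube point lies on $I$, the first two terms total at most $U_{I'}(z')$. Otherwise $\operatorname{dist}_I\ge1/J$, and (8) gives the same bound. Equality holds for her own option, which is therefore within $O(\Delta^2)$ of her best.

To remove this error, use the standard discounting argument, attributed to Nisan (see [1]). Multiply all prices by $1-\epsilon_0$, where $\epsilon_0=\delta\Delta/(ma)$. The bundle remains best on $B$, since more expensive options are dominated by it. A main type can switch only to an option whose original price is at least that of her own option minus $O(\Delta^2)/\epsilon_0=ma\,O(\delta)$. So she pays at least $ma(q-O(\delta))$.

By Lemma 2(c) and (7), the resulting menu $Q$ satisfies
$$\mathrm{Ex}(Q)=\mathrm{Rev}(Q)-f(B)c\ \ge\ \frac\Delta W\sum_{I,e}\omega_{I,e}R_e-O(\delta\Delta)=\Omega(\Delta).\tag{10}$$

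### 5.5 Proof of the Theorem for fixed $n$

For $n=1$, (6) and (10) prove Part 1. They also show that $Q_0$ is optimal exactly in the no-case. Since EXP is closed under complement, this proves the claim about bundle prices.

A mechanism within $\varepsilon$ of optimal has $u^*=O(\varepsilon)$ in the no-case, by (6). In the yes-case it has $u^*=\Omega(\Delta)$ for small $\varepsilon$, by (4) and (10). The number $u^*$ is the average utility of the $m$ types $a\mathbf 1+\mathbf 1_j$ in the original mechanism. This proves Part 2.

For fixed $n\ge2$, apply Lemma 4 to the same prior. In the no-case, (6) gives (2) and $\mathcal E\le0$. In the yes-case, use $\frac1nQ+(1-\frac1n)Q_0$ in every quiet context. This respects supply outside $B$ and gives $\mathcal E=(1-f(B))^{n-1}\Omega(\Delta)$. A sufficiently small $\epsilon$ proves Part 1. ∎

## 6. A fixed number of items

### 6.1 A packing problem

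Each of $n$ buyers has a *label* in $\{0,\dots,N-1\}$. A *line* is a pair $(i,\mathbf j_{-i})$ consisting of a buyer and the labels of the others. We are given strictly increasing functions $x^e:\{0,\dots,N-1\}\to(0,1)$, with rewards $R_e$.

A *table* assigns to each line a vector $\omega\ge0$ with $\sum_e\omega_e\le1$. It is *feasible* if
$$\sum_i\sum_e\omega_e(i,\mathbf j_{-i})\,x^e(j_i)\le1\qquad\text{for every label profile }\mathbf j.$$
Its reward $\mathcal R(\omega)$ is the sum of $\sum_e\omega_eR_e$ over all lines. Let $\mathcal R^*$ be the largest reward of a feasible table.

**Lemma 5.** *From the game one can compute in polynomial time such a problem, a line $l_0$, and rationals $\mathcal R_0$, $x_0$ and $\Gamma>0$, with the following properties. In the no-case $\mathcal R^*=\mathcal R_0$, and in the yes-case $\mathcal R^*\ge\mathcal R_0+\Gamma$. Some optimal table $\omega^*$ has total mass $1$ on every line. Put $x_*=x_0$ in the no-case and $x_*=x_0-4\Gamma$ in the yes-case. Then every feasible table satisfies*
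$$\mathcal R(\omega)\le\mathcal R^*-\Gamma\Bigl(1-\sum_{e:\,x^e(0)=x_*}\omega_e(l_0)\Bigr).\tag{11}$$

*Proof.* **Playing the game with labels.** Identify the states with the residues modulo $|G|$. Let $n=k+1$ and $N=2k|G|+1$. Identify the labels $j\ge1$ bijectively with the triples (cell, bit, $j\bmod|G|$). The state of a profile $\mathbf j$ is $|\mathbf j|\bmod|G|$.

On a line whose other labels sum to $S$, define the following *actions*, each with a vector $z\in\mathbb R^N$ and a reward $r$. Here $[j]$ is a unit vector.

- *Idle:* $z=0$ and $r=0$.
- *Stop at $j\ge1$:* $z=[j]$, and $r$ is the indicator that the state $S+j$ accepts.
- *Move at $j\ge1$:* suppose $j$ has cell $i$ and bit $b$, and $g\equiv S+j$ lies in $G_i$. For each move $(g,b)\to(g',b'),(g'',b'')$, take $z=[j]-\frac12[j']-\frac12[j'']$ and $r=0$. The label $j'$ has cell $i$, bit $b'$ and $S+j'\equiv g'$, and $j''$ is defined likewise.

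Stops and moves define a one-player game on label profiles. Let $\mathcal V\in[0,1]$ be its value.

Let $l_0$ be a line on which the other buyers hold each cell once and their label sum $S_0$ is congruent to $g_0$. Consider a profile $(0,\mathbf j_{-i})$ with sum $S_0$. If a cell is missing, the first sweep cannot finish, so $\mathcal V=0$. Otherwise the game is the original one. So at such profiles, $\mathcal V\le\frac12$ in the no-case. In the yes-case $\mathcal V\in\{0,1\}$, with value $1$ on $l_0$.

**The functions and rewards.** An index $e$ consists of a *guess* $S\in\{0,\dots,(n-1)(N-1)\}$, an action for $S$, and a *flag* $\iota\in\{0,1\}$. The flag may be $1$ only if $S=S_0$. Put
$$\beta=\frac1{4n^2N},\qquad M=(T+1)nN^{n-1},\qquad \Gamma=\frac\beta{16(2M+1)},$$
$$z_e=Mz-\iota[0],\qquad r_e=Mr-\tfrac34\iota,\qquad x^e(j)=\frac1n+\beta\bigl((n-1)j-S\bigr)+4\Gamma z_e(j).$$
Since $4\Gamma\|z_e\|_1\le\beta/4$, each $x^e$ is strictly increasing with values in $(0,1)$. If all buyers guess correctly, the terms other than $4\Gamma z_e$ sum to exactly $1$ at every profile.

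Let $Y(S)=\sum_j\bigl(\frac1n+\beta((n-1)j-S)\bigr)$ and $\phi(S)=1+Y(S)^2/(2\beta N)$. With $C=4(2N+3)/(\beta N)$, put
$$R_e=C\Bigl[\phi(S)+\sum_j(S+j)\,x^e(j)\Bigr]+4\Gamma r_e .$$

**A dual solution.** Charge the price $C|\mathbf j|+\mathcal V(\mathbf j)\ge0$ per unit of supply at $\mathbf j$. On a line with true sum $S'$, the *profit* of $e$, meaning its reward minus its charges, is
$$C\bigl[\phi(S)+(S-S')|x^e|\bigr]+4\Gamma r_e-\mathcal V\cdot x^e,$$
where $\mathcal V$ is restricted to the line. We have
$$\phi(S)+(S-S')Y(S)=\phi(S')-\tfrac{\beta N}2(S-S')^2 .$$
So the bracket equals $\phi(S')$ for a correct guess, and is at most $\phi(S')-\beta N/4$ for a wrong one. The other terms total at most $N+1$ in absolute value. Hence wrong guesses, and unused mass, fall short of the maximum profit by at least $1$.

For a correct guess, the profit is a constant that depends on the line, plus
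$$4\Gamma\Bigl[M(r-\mathcal V\cdot z)+\iota\bigl(\mathcal V(0,\mathbf j_{-i})-\tfrac34\bigr)\Bigr].$$
The first term in the bracket is nonpositive by the Bellman inequalities. It vanishes for idling, and for the actions used by a surely winning strategy. The worse choice of flag loses at least $\Gamma$.

**A matching table.** Guess correctly on every line. Set the flag exactly on the lines with sum $S_0$ and $\mathcal V(0,\mathbf j_{-i})=1$. For each flagged line, run a surely winning strategy from $(0,\mathbf j_{-i})$. On each line, give each action mass equal to its total expected number of uses divided by $M$, and put the remaining mass on idling.

At every profile, expected departures and stops equal expected arrivals and starts. So the vectors $z_e$ cancel, and every supply constraint is tight. Every index used maximizes profit. By linear programming duality, this table $\omega^*$ is optimal.

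Its reward is $\mathcal R_0$ plus $\Gamma$ times the number of flagged lines, where
$$\mathcal R_0=C\Bigl(\sum_{\text{lines}}\phi(S)+\sum_{\mathbf j}|\mathbf j|\Bigr).$$
This is computable in polynomial time, since $\phi$ is quadratic. Finally, put $x_0=\frac1n-\beta S_0$. The profit gaps on $l_0$ give (11). ∎

### 6.2 The prior

Fix $m\ge2$ and a small rational $\eta>0$, chosen before $\delta$. Write $O_0(\cdot)$ for constants that depend only on $m$ and the packing problem.

Choose $\eta_e\in[0,\eta]$ so that the functions $\tilde x^e=(1-\eta_e)x^e$ have distinct sums. Let $\mu_e^0$ be the distribution on $\{0,\dots,N\}$ with distribution function $\tilde x^e$. Its mean is $\pi_e=N-|\tilde x^e|$. Let $\mu^1_e$ be the point mass at $\pi_e$.

Apply Lemma 2 with $L=N$ and $C_0=1$. The column $\lambda=0$ consists of the integers $0,\dots,N$, and $DU_e(j,0)=\tilde x^e(j)$.

Put $\Delta=\delta^4$, $p=\delta^5$ and $a=2p^{1-m}$. Define
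$$t(\sigma,\lambda)=\Bigl(a+1-\frac\lambda{4m}-\Delta(N-\sigma),\ a+\frac\lambda{4m},\ a,\dots,a\Bigr).$$
For $z\in X^-$, let $\mathcal O_z$ be the orbit of $t(z)$. The prior has the following values.

- The value $a$ has probability $p$.
- For each column $\lambda>0$, the value $a+\lambda/(4m)$ has probability $p\delta$.
- For each $z=(\sigma,\lambda)\in X^-$, the *upper value* $t_1(z)$ has the probability that gives $\mathcal O_z$ weight $\Delta W_z$, where
$$W_z=(1-\delta^2w_*)\,\mathbf 1[\lambda=0]+\delta^2w_z .$$
This probability is $O(\delta^4)$ for $\lambda=0$ and $O(\delta^5)$ otherwise.
- The value $a+1$ has the remaining probability.

The prior is admissible for small $\delta$. Types that contain $a+1$ or two upper values lie in $B$. So a type outside $B$ and outside all $\mathcal O_z$ is of one of three kinds.

1. It has no upper value. These types have weight $O(\delta^5)$ and $c-|t|\ge\frac34$.
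2. It has one upper value $t_1(\sigma,\lambda)$, and the column parameters of its other values sum to less than $\lambda$. These types have weight $O(\delta^5)$ and $c-|t|=\Omega(1)$.
3. Those parameters sum to exactly $\lambda$, and at least two of them are nonzero. These types have weight $O(\delta^7)$ and $c-|t|=\Omega(\Delta)$.

The $m$ types in $\mathcal O_{(j,0)}$ represent label $j$. Conditioned on lying outside $B$, a type is within $O(\delta)$ in total variation of the uniform distribution on these $mN$ types.

### 6.3 Upper bound

Symmetrize any menu, and put $U=(u\circ t)/\Delta$, $q(z)=\bar x(t(z))$ and $h=u^*/\Delta$. The first coordinate of $t(z)$ is its largest. So symmetry and incentive compatibility give $q(z)\le x_1(t(z))\le DU(z)\le1$. Together with Lemma 3(a), this shows that $P=(U,q,h)\in\mathcal K$. Decompose $P$ by Lemma 2(d), so that $\sum_e\omega_e\le1$.

By Lemma 3(a), the three remaining kinds of types contribute $O(\delta^3)u^*$ in Lemma 3(b). Using $\sum_jq(j,0)\le h$ and $h\le N\sum_e\omega_e+\rho$, we get
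$$\begin{aligned}\mathrm{Ex}(Q)&\le\Delta\Bigl[\sum_zW_zq(z)-h+O(\delta^3)h\Bigr]\le\delta^6\bigl[\Phi(P)+O(\delta)h\bigr]\\&\le\delta^6\Bigl[\sum_e\omega_e\bigl(R_e+O(\delta)\bigr)-\frac\rho2\Bigr].\end{aligned}\tag{12}$$
The decomposition also gives
$$0\le q(j,0)-\sum_e\omega_e\tilde x^e(j)\le\rho.\tag{13}$$
Since $\tilde x^e(0)=\Omega(1)$, it follows that $\mathrm{Ex}(Q)\le O(\delta^6)q(0,0)$. The right side of (2) is at least $\Omega(\delta^4)q(0,0)$. Thus (2) holds for small $\delta$.

Put $\mathcal S=\delta^6\bigl((1-f(B))/N\bigr)^{n-1}$, and apply Lemma 4 with $\epsilon=\delta\mathcal S$.

Take any mechanism for $F'$. For each line, average $\omega$ and $\rho$ over the $m^{n-1}$ contexts that represent it, obtaining $\bar\omega$ and $\bar\rho$. Average the supply constraints over the items and over the type profiles that represent a given label profile. By (13), this shows that $(1-\eta)\bar\omega$ is a feasible table.

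Let $\bar\omega_*$ be the mass of $\bar\omega(l_0)$ on the indices with $x^e(0)=x_*$. Then (11) and (12) give
$$\mathcal E/\mathcal S\le\mathcal R^*-\Gamma(1-\bar\omega_*)-\tfrac14\bar\rho(l_0)+O_0(\eta)+O(\delta).\tag{14}$$

### 6.4 Lower bound

We build a menu $Q_e$ from $U_e$. Let $\ell$ be a piece with $\sigma$-slope $q$ and $\lambda$-slope $-r\le0$. Offer all permutations of the allocation
$$x=(q,\ q-4m\Delta r,\ \dots,\ q-4m\Delta r)$$
at the price $t^*\cdot x-\Delta\ell(N,0)$. Since $r=O(q)$ and $\ell(N,0)\le Nq$, the allocation is valid and the price is at least $ma\,q(1-O(\Delta))\ge0$.

The best permutation gives a type $t$ the utility $\Delta\ell(\sigma,\lambda)$, where
$$\sigma=N+\frac{|t|-c}\Delta,\qquad \lambda=4m\bigl(|t|-\max_jt_j-(m-1)a\bigr)\ge0 .$$
On $B$ we have $\sigma\ge N$, so $\ell(\sigma,\lambda)\le\ell(\sigma,0)\le\sigma-\pi_e$. These types therefore take the grand bundle at price $c-\Delta(N-\pi_e)$. The types in $\mathcal O_z$ take the piece that equals $U_e$ on $[z,z^+]$. All other types take any best option.

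Since $\sum_jDU_e(j,0)=N-\pi_e$, Lemma 2(c) gives
$$\mathrm{Ex}(Q_e)\ge\Delta\Bigl[\sum_zW_z\,DU_e(z)-(N-\pi_e)-O(\Delta)\Bigr]=\delta^6\bigl(R_e-O(\delta^2)\bigr).$$

In a context that represents a line, use the mixture $\sum_e\omega^*_eQ_e$. In every other quiet context, use $Q_0$.

Consider a profile with no type in $B$. If all its types represent labels, feasibility of $\omega^*$ gives supply. Otherwise at most one buyer faces a menu other than $Q_0$, and supply holds again. So Lemma 4(b) applies, with
$$\mathcal E/\mathcal S\ge\mathcal R^*-O(\delta).\tag{15}$$

### 6.5 Proof of the Theorem for fixed $m$

Choose $\eta$ sufficiently small. Then choose $\delta$ so that all the $O(\delta)$ errors are at most $\eta$. Put
$$\vartheta=\kappa\bigl(\Pi_0+\mathcal S(\mathcal R_0+\Gamma/2)\bigr),\qquad \varepsilon=\kappa\delta\mathcal S .$$
Lemmas 4 and 5, together with (14) and (15), prove Part 1.

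For a mechanism within $\varepsilon$ of optimal, the same inequalities show that $1-\bar\omega_*$ and $\bar\rho(l_0)$ are $O_0(\eta)$. Each is an average of $m^{n-1}$ nonnegative numbers. So the same bounds, with a larger constant, hold at any one context that represents $l_0$.

Fix such a context. By (13),
$$|q(0,0)-x_*|=O_0(\eta)<\Gamma .$$
The number $q(0,0)$ is the buyer's average allocation over the $m$ profiles in which she reports a type of label $0$ in this context. The two possible values of $x_*$ differ by $4\Gamma$, so these outcomes decide membership. This proves Part 2. ∎

## 7. Remarks

Dividing all values by the largest one puts every prior above on $(0,1]$. As in [9], the reductions use numbers written in binary and exponentially small gaps, so they do not rule out approximation schemes. They concern randomized mechanisms; for deterministic ones, see the #P-hardness results of [3, 9]. The complexity for fixed $K\ge3$, with both $n$ and $m$ growing, remains open.
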